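\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Category of affine varieties and Milnor fibres]
{Lusternik--Schnirelmann category of affine varieties and Milnor fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lusternik--Schnirelmann category of a complex affine
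variety is bounded by a function of its degree $d$ alone: it is less than
$2d^2-d$, whatever the dimension and the singularities. For a constructible
set described by $r$ polynomials of degree at most $d$, in any number of
variables, the category is at most $2r\binom{r+d}{d-1}$. Thus category,
topological complexity and cup length with arbitrary coefficients satisfy a
uniformity of Stillman type, although the Betti numbers do not. We also prove
sharp bounds for fibres of functions. The Milnor fibre of a holomorphic germ
of multiplicity $m$ has category at most $m-1$, and the general fibre of a
polynomial of degree $d$ has category at most $d-1$. As an application, on a
projective variety of degree $d$ every product of $8d^2$ integral cohomology
classes of positive degree is divisible by the hyperplane class.
\end{abstract}

\maketitle

\section{Introduction}

Oleinik and Petrovskii, Thom and Milnor bounded the Betti numbers of an
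algebraic set in terms of the degrees of its equations and the number of
variables, see \cite{Milnor1964}. The number of variables cannot be dropped,
since the hypersurface $x_1^d+\cdots+x_n^d=1$ is homotopy equivalent to a
wedge of $(d-1)^n$ spheres. The length of products in cohomology is controlled
by a different invariant, the Lusternik--Schnirelmann category $\cat$. Its
classical bounds also involve the dimension. For a complex affine variety $X$,
the theorem of Andreotti and Frankel \cite{AF} and its singular version
\cite{Hamm} give $\cat X\leq\dim_\C X$. For the Milnor fibre $F$ of a germ in
$n$ variables with critical locus of dimension $s\leq n-2$, the connectivity
theorem of Kato and Matsumoto \cite{KM} gives $\cat F\leq (n-1)/(n-s-1)$.

\vskip .2cm

In commutative algebra, many invariants of $r$ polynomials of degree at most
$d$ are bounded independently of the number of variables. The model case is
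Stillman's conjecture on projective dimension, proved by Ananyan and Hochster
\cite{AH}. Erman, Sam and Snowden \cite{ESS} survey this phenomenon and the
problem of finding which invariants exhibit it. We are concerned here with the
following instance of that problem.

\begin{question}
Is the category of a complex affine variety bounded in terms of its degree, or
of the number and degrees of its equations, independently of its dimension?
\end{question}

We do not know a printed source for the question in this form. A transfer
argument bounds the \emph{rational} cup length, but it gives no information on
torsion at small primes or on the category. To our knowledge no such bound was
known, even for the mod $2$ cup length of cubic hypersurfaces.

\vskip .2cm

We answer the question affirmatively. The work has three parts.
\begin{itemize}
\item[(A)] We present the variety as a branched covering of an affine space,
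and contract the base along arcs that avoid the branch locus except possibly
at one end. The base is cut into few strata, over each of which both the arc
and the sheet can be chosen continuously.
\item[(B)] For a constructible set we move each point inside a linear section
of bounded dimension. These sections come from a universal family whose
dimension does not depend on the number of variables.
\item[(C)] For a fibre of a function we pass to the preimage of a convex set.
This preimage meets suitable complex lines in unions of topological discs, and
the discs fit together into a few contractible open sets.
\end{itemize}

The degree of a reducible variety is the sum of the degrees of its irreducible
components. Our main results are the following two theorems.

\begin{thm}\label{degree}
Let $X\subset\C^n$ be a closed subvariety of degree $d\geq1$. Then
$$\cat X\leq 2d^2-d-1.$$
\end{thm}

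\begin{thm}\label{equations}
Let $f_1,\ldots,f_r$ be polynomials on $\C^n$ of degree at most $d$, where
$r,d\geq1$. Let $Z\subset\C^n$ be any Boolean combination of their zero sets.
Then
$$\cat Z\leq 2r\binom{r+d}{d-1}.$$
\end{thm}

For instance, a hypersurface of degree $d$ has category at most $d(d+1)$, and
an intersection of $r$ quadrics has category at most $2r(r+2)$.

\begin{cor}\label{consequences}
Let $X$ be a connected affine variety of degree $d$.
\begin{enumerate}
\item Any product of $2d^2-d$ cohomology classes of positive degree vanishes,
for arbitrary constant or local coefficients.
\item The topological complexity of $X$ is at most $4d^2-2d-2$.
\item If $X$ is aspherical, then $\pi_1(X)$ has cohomological dimension less
than $2d^2-d$.
\end{enumerate}
\end{cor}

For Milnor fibres, general fibres and complements we obtain the best possible
bounds. In the local statement the multiplicity takes the place of the degree.

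\begin{thm}\label{milnor}
Let $f:(\C^n,0)\to(\C,0)$ be a nonzero holomorphic germ of multiplicity $m$,
with arbitrary critical locus. Let $F$ be its Milnor fibre, and let
$B_\varepsilon$ be a small ball about $0$. Then
$$\cat F\leq m-1\qquad\text{and}\qquad
\cat\bigl(B_\varepsilon\setminus f^{-1}(0)\bigr)\leq m.$$
\end{thm}

\begin{thm}\label{polynomial}
Let $d\geq 1$.
\begin{enumerate}
\item Let $f:\C^n\to\C$ be a polynomial of degree $d$. For every $c\in\C$ and
all small $\varepsilon>0$, the tube $\{|f-c|<\varepsilon\}$ has category at
most $d-1$. In particular, so does the general fibre of $f$.
\item Let $V\subsetneq\C^n$ be the common zero set of any number of
polynomials of degree at most $d$. Then
$\cat(\C^n\setminus V)\leq\TC(\C^n\setminus V)\leq d$.
\end{enumerate}
\end{thm}

The category of a projective variety is at least its dimension, because of the
powers of the hyperplane class. As an application, we show that this class
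accounts for all long products.

\begin{cor}\label{projective}
Let $X\subset\PP^n$ be a complex projective variety of degree $d$, with
hyperplane class $h$, and let $R$ be a commutative ring. Then any product of
$8d^2-2d$ classes of positive degree in $H^*(X;R)$ is divisible by $h$.
\end{cor}

\noindent\textbf{Comparison with known results.}
\begin{itemize}
\item Berstein and Edmonds \cite{BE} bounded the degree of a branched covering
of manifolds from below by the ratio of the rational cup lengths. Gugnin
\cite{Gugnin} obtained an inequality of this kind for more general branched
coverings. Applied to a Noether normalization, the transfer method shows that
the rational cup length of an irreducible affine variety of degree $d$ is less
than $d$. It requires $d!$ to be invertible. This is the closest earlier work
that we know.
\item Theorem \ref{milnor} contains the upper bounds in the computations of
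$\cat SU(k)$ by Singhof \cite{Singhof}, and of $\cat SU(k)/SO(k)$ and
$\cat SU(2k)/Sp(k)$ by Mimura and Sugata \cite{MS}. See Example
\ref{matrices}.
\item Zariski \cite{Zariski} asked whether the embedded topological type of a
hypersurface germ determines its multiplicity. Theorem \ref{milnor} does not
answer this, but it gives a lower bound for the multiplicity that depends only
on that topological type.
\item Covering a space by the sets on which one of several fixed choices
avoids a finite obstacle is an old device. It is used for eigenvalues in
\cite{Singhof,MS}. The grouping of strata in Section \ref{sec:degree} is a
variant of the usual proof of the product inequality for category \cite{CLOT}.
\item Theorems \ref{milnor} and \ref{polynomial} are sharp. We do not claim
this for Theorems \ref{degree} and \ref{equations}. The largest category of an
affine variety of degree $d$ lies between $d-1$ and $2d^2-d-1$, and we do not
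determine it.
\end{itemize}

Section \ref{sec:prelim} collects the facts that we need about category,
semialgebraic sets and linear projections. Theorems \ref{degree} and
\ref{equations} are proved in Sections \ref{sec:degree} and
\ref{sec:equations}, and the sharp bounds in Section \ref{sec:sharp}. Section
\ref{sec:applications} contains the applications and examples. The appendix
proves two preliminary statements.

\vskip .2cm
All varieties are complex and carry the classical topology.

\section{Preliminaries}\label{sec:prelim}

\subsection{Category and topological complexity}

\begin{defn}
A subset $A$ of a space $X$ is \textbf{categorical} if the inclusion $A\to X$
is homotopic to a locally constant map. The \textbf{category} $\cat X$ is the
least $k$ such that $X$ is the union of $k+1$ open categorical subsets.
\end{defn}

For a path connected space this is the usual normalized category. For a
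locally path connected space it is the supremum of the categories of the
components. It is a homotopy invariant. If $\cat X\leq k$, then any product of
$k+1$ cohomology classes of positive degree vanishes, for arbitrary local
coefficients. If $X$ has the homotopy type of a connected aspherical CW
complex, then the cohomological dimension of $\pi_1(X)$ is at most $\cat X$.
See \cite{CLOT} for these facts.

The \textbf{topological complexity} $\TC(X)$ of a path connected space is the
least $k$ such that $X\times X$ is the union of $k+1$ open sets, on each of
which a path from $x$ to $y$ can be chosen continuously in $(x,y)$. For the
spaces considered here, $\cat X\leq\TC(X)\leq2\cat X$, see \cite{Farber}.

\begin{lem}\label{sandwich}
Let $i:X'\to X$ be a homotopy equivalence. If $i(X')$ is contained in the
union of $k+1$ open categorical subsets of $X$, then $\cat X\leq k$.
\end{lem}

\begin{proof}
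Let $j$ be a homotopy inverse of $i$, and let $U\subset X$ be categorical. The
inclusion $i^{-1}(U)\to X'$ is homotopic to the restriction of $j\circ i$,
hence to a locally constant map. So $\cat X=\cat X'\leq k$.
\end{proof}

\subsection{Semialgebraic sets}

We use two standard theorems, see \cite[Theorems 9.2.1 and 9.3.2]{BCR}.
\begin{itemize}
\item \emph{Triangulation.} Given finitely many semialgebraic subsets of
$\R^N$, the sphere $\R^N\cup\{\infty\}$ has a finite semialgebraic
triangulation in which each of them is a union of open simplices.
\item \emph{Hardt triviality.} Let $\varphi:S\to T$ be a continuous
semialgebraic map, and let $S_1,\ldots,S_l\subset S$ be semialgebraic. Then
$T$ has a finite semialgebraic partition such that, over each part, $\varphi$
is a trivial bundle with a trivialization in which every $S_i$ is a product.
\end{itemize}

The next lemma frees us from working with open sets. It is a special case of
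a result of Srinivasan \cite{Srinivasan}; a direct proof is in the appendix.

\begin{lem}\label{pieces}
If a semialgebraic set $X$ is the union of $k+1$ semialgebraic categorical
subsets, then $\cat X\leq k$.
\end{lem}

\subsection{Linear projections}

Let $X\subset\C^n$ be an irreducible closed subvariety of codimension $c$. We
call a linear subspace $W\subset\C^n$ of dimension $c$ \textbf{admissible} for
$X$ if the closures of $W$ and $X$ in $\PP^n$ have no common point at
infinity. A general $W$ is admissible. The following form of Noether
normalization is classical, and its proof is recalled in the appendix.

\begin{prop}\label{noether}
Let $X$ have degree $d$, let $W$ be admissible, and let $\pi:X\to\C^n/W$ be
the projection.
\begin{enumerate}
\item The map $\pi$ is a finite surjective morphism. It is proper and open,
and its fibres have at most $d$ points.
\item There is a nonzero polynomial $\delta$ on $\C^n/W$, of degree at most
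$d(d-1)$, such that $\pi$ is a $d$-sheeted covering over $\{\delta\neq0\}$.
\end{enumerate}
\end{prop}

\subsection{A family of arcs}

For each integer $a\geq0$ put
\begin{equation}\label{arcs}
\gamma_a(s)=s+\sqrt{-1}\,a\,s(1-s),\qquad 0\leq s\leq1 .
\end{equation}
These arcs join $0$ to $1$ in $\C$. Their interiors
$\Gamma_a=\gamma_a((0,1))$ are pairwise disjoint and contain neither $0$ nor
$1$. Hence a set of at most $k$ points misses one of
$\Gamma_0,\ldots,\Gamma_k$.

\section{A stratification for affine varieties}\label{sec:degree}

Let $X$ be irreducible of dimension $q$ and degree $d$, and put $D=d(d-1)$.
Fix $\pi:X\to\C^q$ and $\delta$ as in Proposition \ref{noether}. After a
translation we may assume that $\delta(0)\neq0$. Write
$\pi^{-1}(0)=\{p_1,\ldots,p_d\}$.

\subsection{The strata}

For $y\in\C^q$, the polynomial $\delta_y(t)=\delta(ty)$ has degree at most $D$
and does not vanish at $t=0$.

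\begin{defn}
Let $k(y)$ be the order of vanishing of $\delta_y$ at $t=1$. Put
\begin{align*}
B(y)&=\{a\in\{0,\ldots,D\}\mid \delta_y\text{ has a zero on }\Gamma_a\},\\
e(y)&=d-|\pi^{-1}(y)|,\\
\nu(y)&=|B(y)|+2k(y)+e(y).
\end{align*}
The \textbf{strata} are the semialgebraic sets $Y_c=\nu^{-1}(c)$.
\end{defn}

Counting the zeros of $\delta_y$ gives $|B(y)|+k(y)\leq D$. So $B(y)$ is a
proper subset of $\{0,\ldots,D\}$, and
\begin{equation}\label{range}
0\leq\nu(y)\leq 2D+d-1=2d^2-d-1 .
\end{equation}

\begin{lem}\label{constant}
The functions $B$, $k$ and $e$ are locally constant on each stratum.
\end{lem}

\begin{proof}
Fix $y_0\in\C^q$, and write $B_0,k_0,e_0$ for the values at $y_0$. Choose an
open disc $\Delta$ about $1$ whose closure contains no zero of $\delta_{y_0}$,
except possibly $1$. For $y$ close to $y_0$ the following hold.
\begin{itemize}
\item The polynomial $\delta_y$ has exactly $k_0$ zeros in $\Delta$, counted
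with multiplicity, by Rouch\'e's theorem. In particular $k(y)\leq k_0$.
\item For $a\in\{0,\ldots,D\}\setminus B_0$, it has no zero on the compact set
$\gamma_a([0,1])\setminus\Delta$, because $\delta_{y_0}$ has none.
\item We have $e(y)\leq e_0$, because $\pi$ is open.
\end{itemize}
By the second point, each $a\in B(y)\setminus B_0$ gives a zero of $\delta_y$
in $\Delta\setminus\{1\}$. Different $a$ give different zeros. Hence
$|B(y)\setminus B_0|\leq k_0-k(y)$, and
$$\nu(y)\leq|B_0|+k_0+k(y)+e(y)\leq\nu(y_0).$$
Suppose that $\nu(y)=\nu(y_0)$. Then $k(y)=k_0$ and $e(y)=e_0$. It follows
that $B(y)\subset B_0$ and $|B(y)|=|B_0|$, so $B(y)=B_0$.
\end{proof}

\subsection{Lifting the arcs}

Fix a stratum $Y_c$. Let $a(y)$ be the least index that is not in $B(y)$, and
put
$$\lambda:Y_c\times[0,1]\to\C^q,\qquad\lambda(y,s)=\gamma_{a(y)}(s)\,y .$$
This map is continuous by Lemma \ref{constant}. It satisfies $\lambda(y,0)=0$
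and $\lambda(y,1)=y$, and $\delta(\lambda(y,s))\neq0$ for $s<1$. By the
homotopy lifting property of coverings, there are unique continuous lifts
$$H_j:Y_c\times[0,1)\to X,\qquad H_j(y,0)=p_j,\qquad j=1,\ldots,d.$$
For $s<1$ the points $H_j(y,s)$ make up the whole fibre over $\lambda(y,s)$.

\begin{lem}\label{extend}
Each $H_j$ extends continuously to $Y_c\times[0,1]$. Moreover
$$\pi^{-1}(y)=\{H_1(y,1),\ldots,H_d(y,1)\}\qquad\text{for all }y\in Y_c .$$
\end{lem}

\begin{proof}
Fix $y_0\in Y_c$, with fibre $\{x_1,\ldots,x_l\}$. Let $N_1,\ldots,N_l$ be
disjoint open neighbourhoods of these points in $X$. Since $\pi$ is proper and
open, $y_0$ has an open neighbourhood $V$ with
$$\pi^{-1}(V)\subset N_1\cup\cdots\cup N_l,\qquad
V\subset\pi(N_1)\cap\cdots\cap\pi(N_l).$$
Choose $s_0<1$ and a neighbourhood $V'$ of $y_0$ in $Y_c$ with
$\lambda(V'\times[s_0,1])\subset V$.

Given $j$, the point $H_j(y_0,s_0)$ lies in exactly one $N_i$. After shrinking
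$V'$ we have $H_j(V'\times\{s_0\})\subset N_i$. Since $[s_0,1)$ is connected,
it follows that $H_j(V'\times[s_0,1))\subset N_i$. The neighbourhoods
$N_1,\ldots,N_l$ can be shrunk at will, and this does not change $i$. Hence
$H_j(y,s)$ tends to $x_i$ as $(y,s)$ tends to $(y_0,1)$ with $s<1$. A
continuous map from a dense subset to a metric space extends continuously if
it has a limit at every point. This proves the first assertion.

By the choice of $V$, each $N_i$ contains a point of the fibre over
$\lambda(y_0,s_0)$. That point is $H_j(y_0,s_0)$ for some $j$, and then
$H_j(y_0,1)=x_i$. This proves the second assertion.
\end{proof}

\begin{prop}\label{categorical}
The set $\pi^{-1}(Y_c)$ is categorical in $X$.
\end{prop}

\begin{proof}
Put $\sigma_j(y)=H_j(y,1)$. The relation $\sigma_i(y)=\sigma_j(y)$ defines a
partition $\Pi(y)$ of $\{1,\ldots,d\}$. By Lemma \ref{extend} it has $d-e(y)$
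blocks. For $y\in Y_c$ near $y_0$, continuity shows that $\Pi(y)$ refines
$\Pi(y_0)$. The two partitions have the same number of blocks by Lemma
\ref{constant}, so they are equal.

For $x\in\pi^{-1}(Y_c)$ let $j(x)$ be the least $j$ with
$\sigma_j(\pi(x))=x$. If $x$ is near $x_0$, then $\sigma_j(\pi(x))=x$ is
possible only when $\sigma_j(\pi(x_0))=x_0$. As $\Pi$ is locally constant, the
points $x$ and $x_0$ correspond to the same block. So $j(x)$ is locally
constant. Therefore $(x,s)\mapsto H_{j(x)}(\pi(x),s)$ is a homotopy from the
locally constant map $x\mapsto p_{j(x)}$ to the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
By \eqref{range} and Proposition \ref{categorical}, an irreducible variety of
degree $d$ is the union of $2d^2-d$ semialgebraic categorical subsets. If $X$
has irreducible components of degrees $d_i$, with $d=\sum_i d_i$, it is
therefore the union of $\sum_i(2d_i^2-d_i)\leq2d^2-d$ such subsets. Now apply
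Lemma \ref{pieces}.
\end{proof}

\section{A universal family of linear sections}\label{sec:equations}

Let $f_1,\ldots,f_r$ be as in Theorem \ref{equations}. Adding unused variables
does not change the homotopy type of $Z$, so we assume $n\geq r$. For
$I\subset\{1,\ldots,r\}$ define the \textbf{cell}
$$C_I(f)=\{x\in\C^n\mid f_i(x)=0\text{ if and only if }i\in I\}.$$
We use the same notation for any $r$-tuple of polynomials. The set $Z$ is a
union of cells.

\subsection{Construction of the family}

Consider the finitely many pairs $(I,Y)$, where $Y$ is an irreducible
component of $\{f_i=0\mid i\in I\}$ that meets $C_I(f)$. The codimension
$c(Y)$ is at most $r$, and $Y\setminus C_I(f)$ is a proper closed subvariety
of $Y$.

Choose a flag of linear subspaces $W_0\subset W_1\subset\cdots\subset W_r$,
with $\dim W_c=c$, such that $W_{c(Y)}$ is admissible for every such $Y$. The
image of $Y\setminus C_I(f)$ in $\C^n/W_{c(Y)}$ is a proper closed subvariety.
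So, after moving the origin to a general point, we have
\begin{equation}\label{origin}
Y\cap W_{c(Y)}\subset C_I(f)\qquad\text{for every pair }(I,Y).
\end{equation}
Let $\Sigma\subset W_r$ be the union of the finite sets $Y\cap W_{c(Y)}$.

\begin{defn}
Let $\mathcal P$ be the affine space of all $r$-tuples $g=(g_1,\ldots,g_r)$ of
polynomials of degree at most $d$ on $W_r\times\C$ such that
$g_i(w,0)=f_i(w)$. We call $g$ \textbf{good} if the point $(0,1)$ can be
joined to a point of $\Sigma\times\{0\}$ by a path inside a single cell of
$g$.
\end{defn}

We can write $g_i=f_i(w)+t\,g_i'(w,t)$ with $\deg g_i'\leq d-1$. Hence
$$N:=\dim_\C\mathcal P=r\binom{r+d}{d-1}.$$
Each $x\in\C^n$ defines an element $g^x\in\mathcal P$ by
$g^x_i(w,t)=f_i(w+tx)$. The map $x\mapsto g^x$ is polynomial.

\begin{lem}\label{good}
The tuple $g^x$ is good for every $x\in\C^n$.
\end{lem}

\begin{proof}
Let $x\in C_I(f)$. Choose a pair $(I,Y)$ with $x\in Y$, and put $c=c(Y)$ and
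$$E=\{(w,t)\in W_c\times\C\mid w+tx\in Y\}.$$
The projection $t:E\to\C$ is the base change of $Y\to\C^n/W_c$ along
$t\mapsto tx$. By Proposition \ref{noether} it is finite and open. So $E$ has
dimension at most one and no isolated points.

Let $E_0$ be an irreducible component of $E$ through $(0,1)$. It is a curve
that is finite over $\C$, so it contains a point $(p,0)$. Here
$p\in Y\cap W_c\subset\Sigma$. The set $E_0\cap C_I(g^x)$ is Zariski open in
the irreducible curve $E_0$, so it is path connected. It contains $(0,1)$, and
it contains $(p,0)$ by \eqref{origin}.
\end{proof}

\subsection{Choosing the paths continuously}

\begin{proof}[Proof of Theorem \ref{equations}]
Apply Hardt triviality to the projection
$\mathcal P\times(W_r\times\C)\to\mathcal P$ and to the finitely many subsets
$$\{(g,u)\mid u\in C_I(g)\},\qquad \mathcal P\times\{(0,1)\},\qquad
\mathcal P\times\{(p,0)\}\quad(p\in\Sigma).$$
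Refine the resulting partition of $\mathcal P$ into the open simplices of a
triangulation.

Let $\tau$ be an open simplex that contains a good tuple. Choose a path for
that tuple as in the definition, and transport it by the trivialization over
$\tau$. This gives a point $p_\tau\in\Sigma$ and a continuous map
$$(w_\tau,t_\tau):\tau\times[0,1]\to W_r\times\C .$$
For each $g\in\tau$, this map restricts to a path from $(p_\tau,0)$ to $(0,1)$
inside a single cell of $g$.

For $0\leq j\leq2N$, let $Z_j$ be the set of $x\in Z$ such that $g^x$ lies in
an open simplex of dimension $j$. Call that simplex $\tau(x)$. It contains a
good tuple by Lemma \ref{good}. The sets $Z_j$ are semialgebraic and cover
$Z$. The closure of an open simplex meets no other open simplex of the same
dimension, so $\tau(x)$ is locally constant on $Z_j$. Hence
$$H(x,s)=w_{\tau(x)}(g^x,s)+t_{\tau(x)}(g^x,s)\,x$$
is continuous on $Z_j\times[0,1]$. It satisfies $H(x,0)=p_{\tau(x)}$ and
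$H(x,1)=x$. Since $f_i(w+tx)=g_i^x(w,t)$, the path $H(x,\cdot)$ stays in the
cell of $f$ that contains $x$, and so in $Z$. Thus $Z_j$ is categorical in
$Z$, and Lemma \ref{pieces} gives $\cat Z\leq2N$.
\end{proof}

\section{Sharp bounds for fibres and complements}\label{sec:sharp}

\subsection{A cover by contractible sets}

We write points of $\C^n$ as $(y,t)\in\C^{n-1}\times\C$, and we put
$f_y(t)=f(y,t)$.

\begin{lem}\label{discs}
Let $Y\subset\C^{n-1}$ be an open ball, $\Delta\subset\C$ an open disc and
$\Omega\subset\C$ a bounded convex open set. Let $f$ be holomorphic near
$Y\times\overline\Delta$. Assume that
\begin{enumerate}
\item $f(Y\times\partial\Delta)$ does not meet $\Omega$;
\item there is $w_0\in\Omega$ such that, for every $y\in Y$, the equation
$f_y(t)=w_0$ has exactly $m\geq1$ solutions in $\Delta$, all of them simple.
\end{enumerate}
Then $Q=(Y\times\Delta)\cap f^{-1}(\Omega)$ is the union of $m$ contractible
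open sets.
\end{lem}

\begin{proof}
The solutions in (2) form a covering of the ball $Y$, so they are given by
continuous functions $t_1(y),\ldots,t_m(y)$. Put
$Q_y=\Delta\cap f_y^{-1}(\Omega)$, and let $K$ be a component of $Q_y$.

By (2) the map $f_y$ is nonconstant, hence open. By (1) the map
$f_y:K\to\Omega$ is proper. So it is surjective, and $K$ contains some
$t_j(y)$.

Next we show that $K$ is simply connected. Let $J\subset K$ be a Jordan curve,
with interior $G\subset\Delta$. Since $f_y(J)\subset\Omega$, we have
$$f_y(\overline G)\setminus\Omega=f_y(G)\setminus\Omega .$$
This set is compact, and it is open in the connected unbounded set
$\C\setminus\Omega$. So it is empty, and $G\subset K$. Thus $K$ is a simply
connected plane domain, and it is contractible.

Let $U_j$ be the set of $(y,t)\in Q$ such that $t$ and $t_j(y)$ lie in the
same component of $Q_y$. We have seen that $U_1,\ldots,U_m$ cover $Q$. Each
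$U_j$ is open, because a compact connected neighbourhood of a path in $Q_y$
lies in $Q_{y'}$ for all $y'$ near $y$.

The projection $U_j\to Y$ is the restriction of a product projection to an
open subset, so it is a Serre microfibration. Its fibres are contractible. A
Serre microfibration with weakly contractible fibres is a Serre fibration
\cite[Lemma 2.2]{Weiss}. Hence $U_j$ is weakly equivalent to $Y$. Being an
open subset of $\C^n$, it is contractible.
\end{proof}

\subsection{Milnor fibres}

Let $f$ be a germ as in Theorem \ref{milnor}. Let $B_\varepsilon$ be the open
ball of radius $\varepsilon$ about $0$, with boundary $S_\varepsilon$. Put
$$P_\varepsilon=B_\varepsilon\cap\{\re f>0\},\qquad
M_\varepsilon=B_\varepsilon\setminus f^{-1}(0).$$
We use the local conic structure of real analytic sets \cite{BV}, applied to
$\{\re f=0\}$ and to $\{f=0\}$. It gives $\varepsilon_0>0$ such that, for
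$0<\varepsilon\leq\varepsilon_0$, the inclusions
$P_\varepsilon\to P_{\varepsilon_0}$ and $M_\varepsilon\to M_{\varepsilon_0}$
are homotopy equivalences, and
$P_\varepsilon\simeq S_\varepsilon\cap\{\re f>0\}$. By Milnor's theorem
\cite[Theorem 4.8]{Milnor1968}, whose proof applies to holomorphic germs, the
map $f/|f|:S_\varepsilon\setminus f^{-1}(0)\to S^1$ is a fibre bundle with
fibre $F$ for small $\varepsilon$. So we may assume that
$P_{\varepsilon_0}\simeq F$.

\begin{proof}[Proof of Theorem \ref{milnor}]
Choose unitary coordinates in which $f_0(t)=f(0,t)$ has order exactly $m$ at
$t=0$. Choose a disc $\Delta$ about $0$ such that
$\{0\}\times\overline\Delta\subset B_{\varepsilon_0}$, and such that $f_0$ and
$f_0'$ have no zero on $\overline\Delta\setminus\{0\}$. Put
$$\eta=\tfrac12\min_{\partial\Delta}|f_0|,\qquad
\Omega=\{w\mid |w|<\eta,\ \re w>0\},\qquad w_0=\eta/2 .$$
By Rouch\'e's theorem the equation $f_0=w_0$ has $m$ solutions in $\Delta$,
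and they are simple. Hence the hypotheses of Lemma \ref{discs} hold for a
small ball $Y$ about $0$, which we choose with
$Y\times\overline\Delta\subset B_{\varepsilon_0}$. For small $\varepsilon$ we
have
$$P_\varepsilon\subset Q\subset P_{\varepsilon_0}.$$
Lemmas \ref{discs} and \ref{sandwich} now give $\cat F\leq m-1$.

For the complement, choose a disc $\Delta'$ about $0$ so small that
$$t_0+\gamma_a(s)(t-t_0)\in\Delta
\qquad(t_0,t\in\Delta',\ 0\leq a\leq m,\ 0\leq s\leq1).$$
Fix $t_0\in\Delta'\setminus\{0\}$. Shrink $Y$ so that, for all $y\in Y$, the
function $f_y$ has at most $m$ zeros in $\Delta$ and $f_y(t_0)\neq0$. Let
$O_a$ be the open set of $(y,t)\in Y\times\Delta'$ such that $f_y$ has no zero
on the closed arc $s\mapsto t_0+\gamma_a(s)(t-t_0)$. The sets
$O_0,\ldots,O_m$ cover $(Y\times\Delta')\setminus f^{-1}(0)$, which contains
$M_\varepsilon$ for small $\varepsilon$. The arcs deform each $O_a$, inside
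$M_{\varepsilon_0}$, into the contractible set $Y\times\{t_0\}$. By Lemma
\ref{sandwich}, $\cat M_{\varepsilon_0}\leq m$.
\end{proof}

\subsection{Polynomials}

A nonconstant polynomial $f:\C^n\to\C$ is a locally trivial fibration over the
complement of a finite set $\Lambda\subset\C$, see \cite{Verdier}.

\begin{proof}[Proof of Theorem \ref{polynomial}]
(1) Choose a ray from $c$ that misses $\Lambda\setminus\{c\}$. Let
$\varepsilon$ be smaller than its distance from $\Lambda\setminus\{c\}$, and
put $T=\{|f-c|<\varepsilon\}$. Hardt triviality for the function $|x|$ on $T$
shows that $T\cap B_R\to T$ is a homotopy equivalence for large $R$. Fix such
an $R$.

Choose unitary coordinates in which $t^d$ has a nonzero coefficient in $f$.
Let $Y\subset\C^{n-1}$ be the ball of radius $R$. For $y\in Y$ the polynomials
$f_y$ have bounded coefficients and a fixed leading coefficient, so their
critical values are bounded. Choose $w_0$ on the ray, larger in absolute value
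than all of these. Let $\Omega$ be the open $\varepsilon$-neighbourhood of the
segment $[c,w_0]$. Let $\Delta$ be a disc about $0$, of radius greater than
$R$, and so large that $f(Y\times\partial\Delta)$ misses $\Omega$. Then Lemma
\ref{discs} applies with $m=d$, and
$$T\cap B_R\subset Q\subset f^{-1}(\Omega).$$

Since $f$ is a fibre bundle over $\Omega\setminus\{c\}$, both $T$ and
$f^{-1}(\Omega)$ deformation retract onto $\{|f-c|\leq\varepsilon/2\}$. So
$T\cap B_R\to f^{-1}(\Omega)$ is a homotopy equivalence, and Lemma
\ref{sandwich} gives $\cat T\leq d-1$. If $c\notin\Lambda$, then $T$ is
homotopy equivalent to $f^{-1}(c)$.

\vskip .2cm
(2) Let $x,y\in\C^n\setminus V$. One of the defining polynomials does not
vanish at $x$, so at most $d$ values of $t$ satisfy $x+t(y-x)\in V$. Hence one
of the paths
$$s\mapsto x+\gamma_a(s)(y-x),\qquad a=0,\ldots,d,$$
avoids $V$. For each $a$, the pairs $(x,y)$ for which this happens form an
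open set, on which the path depends continuously on $(x,y)$.
\end{proof}

\section{Applications and examples}\label{sec:applications}

\subsection{Cohomology rings}

Corollary \ref{consequences} follows from Theorem \ref{degree} and the
properties of category recalled in Section \ref{sec:prelim}. Next we allow the
removal of a subvariety with arbitrarily many equations.

\begin{cor}\label{quasiaffine}
Let $X\subset\C^n$ be a closed subvariety of degree $d$. Let $V$ be the common
zero set of polynomials $u_1,\ldots,u_l$ of degree at most $e$, and put
$b=d(e+1)$. Then $\cat(X\setminus V)\leq2b^2-b-1$.
\end{cor}

\begin{proof}
We use Jouanolou's device. The variety
$$X'=\Bigl\{(x,z)\in X\times\C^l\Bigm|\sum_i z_iu_i(x)=1\Bigr\}$$
is a bundle of affine spaces over $X\setminus V$, so it has the same homotopy
type. Its degree is at most $b$ by the B\'ezout inequality \cite{Heintz}.
Apply Theorem \ref{degree} to $X'$.
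\end{proof}

\begin{proof}[Proof of Corollary \ref{projective}]
Let $X^*$ be the affine cone over $X$ with its vertex removed. Corollary
\ref{quasiaffine} with $e=1$ gives $\cat X^*\leq8d^2-2d-1$. So the product in
question pulls back to zero on $X^*$. By the Gysin sequence of the
$\C^*$-bundle $X^*\to X$, the kernel of $H^*(X;R)\to H^*(X^*;R)$ is the ideal
generated by $h$.
\end{proof}

\begin{example}
The complement of a smooth quadric in $\PP^k$ is an affine variety homotopy
equivalent to $\R P^k$, whose category is $k$. By Theorem \ref{degree}, every
affine variety of this homotopy type has degree greater than $\sqrt{k/2}$, in
every embedding. For even $k$ these varieties are rationally acyclic, so
rational cohomology gives no restriction.
\end{example}

\subsection{Sharpness}

\begin{example}
For $f=x_1x_2\cdots x_d$, the Milnor fibre and the general fibre are homotopy
equivalent to a torus of dimension $d-1$. The complement of $f^{-1}(0)$ is
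homotopy equivalent to a torus of dimension $d$. So all the bounds in Theorems
\ref{milnor} and \ref{polynomial} are attained. Taking $r$ such monomials in
disjoint sets of variables shows that the bound in Theorem \ref{equations}
cannot be lowered below $rd$.
\end{example}

\begin{example}\label{matrices}
Consider the determinant of a $k\times k$ matrix, the determinant of a
symmetric $k\times k$ matrix, and the Pfaffian of a skew-symmetric
$2k\times2k$ matrix. All three have multiplicity $k$. Their Milnor fibres are
homotopy equivalent to
$$SU(k),\qquad SU(k)/SO(k),\qquad SU(2k)/Sp(k).$$
The mod $2$ cohomology of each is an exterior algebra on $k-1$ generators
\cite{MT}. So each has category $k-1$, in agreement with \cite{Singhof,MS},
and Theorem \ref{milnor} is also sharp for simply connected Milnor fibres.
\end{example}

\begin{example}
Theorem \ref{equations} has no analogue over $\R$, even for two equations. A
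real symmetric $n\times n$ matrix $A$ satisfies $\tr A^2=\tr A^3=1$ exactly
when its eigenvalues are $1,0,\ldots,0$. So one quadric and one cubic define
$\R P^{n-1}$, whose category is $n-1$.
\end{example}

\section{Appendix}

\subsection{Proof of Lemma \ref{pieces}}

It suffices to show that a semialgebraic categorical subset $A\subset X$ lies
in an open categorical subset. Choose a finite triangulation in which $X$ and
$A$ are unions of open simplices. Let $b_\sigma$ be the barycentre of the open
simplex $\sigma$. In the barycentric subdivision, each point has a unique
expression $x=\sum_\sigma\mu_\sigma(x)b_\sigma$. The functions $\mu_\sigma$
are continuous, the simplices with $\mu_\sigma(x)>0$ form a chain, and $x$
lies in the largest member of this chain. Put
$$\mu(x)=\sum_{\sigma\subset A}\mu_\sigma(x),\qquad
U=\{x\in X\mid\mu(x)>0\},\qquad
\rho(x)=\frac1{\mu(x)}\sum_{\sigma\subset A}\mu_\sigma(x)b_\sigma .$$
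The set $U$ is open in $X$ and contains $A$, and $\rho$ maps $U$ continuously
into $A$. For $0\leq s<1$ the point $(1-s)x+s\rho(x)$ has the same chain as
$x$, so it lies in $X$. Thus the inclusion $U\to X$ is homotopic to a map that
factors through the inclusion $A\to X$. Hence $U$ is categorical. \qed

\subsection{Proof of Proposition \ref{noether}}

Since $W$ is admissible, $\pi$ is a finite surjective morphism of degree $d$,
and there is a constant $C$ with
\begin{equation}\label{growth}
|x|\leq C(1+|\pi(x)|)\qquad(x\in X).
\end{equation}
A finite surjective morphism from an irreducible variety to a smooth variety
is open in the classical topology. For these facts see
\cite[Chapters 2, 3 and 5]{Mumford}. The general fibre has $d$ points, so by
openness no fibre has more. This proves (1).

Choose a linear form $z$ on $\C^n$ that separates the points of a general
fibre. For general $y$ put
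$$P(y,T)=\prod_{x\in\pi^{-1}(y)}(T-z(x)).$$
The coefficients of $P$ are rational functions of $y$. They are locally
bounded by \eqref{growth}, so they are polynomials. Let $\delta(y)$ be the
discriminant of $P(y,T)$ with respect to $T$. It is nonzero, and
\eqref{growth} gives $\deg\delta\leq d(d-1)$.

Suppose that $\delta(y)\neq0$. Approximate $y$ by general points. Properness
shows that each of the $d$ distinct roots of $P(y,T)$ is a value of $z$ on
$\pi^{-1}(y)$. So this fibre has exactly $d$ points. Choose disjoint open
neighbourhoods of them. By openness, each neighbourhood meets every nearby
fibre, and hence meets it in exactly one point. Therefore $\pi$ is a trivial
$d$-sheeted covering near $y$. This proves (2). \qed

\end{document}
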